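\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
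\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{ACC for minimal log discrepancies and orbifold discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Shokurov's ACC conjecture and index conjecture for finite quotients of klt singularities whose local volume is bounded from below. There is no restriction on the dimension, on the group, or on the size of the minimal log discrepancy, so terminal singularities are included. The proof reads the minimal log discrepancy from the dimension of a moduli space of orbifold discs at a point of bounded complexity, and compares these dimensions as the singularity varies.
\end{abstract}

\maketitle

\section{Introduction and main result}

Shokurov \cite{Sho04} reduced the termination of flips to two conjectures on the minimal log discrepancy (mld): lower semicontinuity and the ascending chain condition (ACC). Li and Zhou \cite{LZ25} related the mld of an isolated Fano cone singularity to moduli spaces of orbifold rational curves, and deduced the upper bound that lower semicontinuity predicts. Landi \cite{Lan26} has since given a proof of lower semicontinuity in general, which leaves the ACC. In this paper we show that moduli spaces of orbifold curves also prove the ACC for a large class of singularities in every dimension.

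We work over $\bC$. The local volume of an $n$-dimensional klt germ is $\hvol=\inf_v A(v)^n\vol(v)$, where $v$ runs over the valuations centered at the point \cite{Li18}. For $\epsilon>0$ and $I\subset[0,1]$, let $\cQ(n,\epsilon,I)$ be the class of $n$-dimensional klt germs $x\in(X,B)$ that admit a finite Galois morphism $\pi:(w\in W)\to(x\in X)$ with
\[
K_W+B_W=\pi^*(K_X+B),\qquad \text{coefficients of }B_W\text{ in }I\cup\{0\},\qquad \hvol(w,W,B_W)\ge\epsilon .
\]
The degree of $\pi$ is arbitrary. So in this class the local volume of $(X,B)$ is not bounded from below, and its Cartier index and embedding dimension are not bounded from above.

\begin{thm}\label{thm-main}
Fix $n$, $\epsilon>0$ and a set $I\subset[0,1]$ satisfying the descending chain condition.
\begin{enumerate}
\item The set of numbers $\mld(x,X,B)$ for germs in $\cQ(n,\epsilon,I)$ satisfies the ACC.
\item If the closure of $I$ lies in $\bQ$, then every accumulation point of this set is rational.
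\item For every $a$ there is $r=r(n,\epsilon,a)>0$ such that $r(K_X+B)$ is Cartier at $x$ for every germ in $\cQ(n,\epsilon,\{0\})$ with $\mld(x,X,B)=a$.
\end{enumerate}
\end{thm}

\begin{rem}
The local volume is lower semicontinuous in families \cite{BL21}. So the theorem applies, for instance, to all finite quotients of all germs having a fixed klt cone as a weighted tangent cone. These germs need not be isolated, quasi-homogeneous or complete intersections, and in general they do not form a bounded family.
\end{rem}

The ACC is known for surfaces \cite{Ale93}, toric pairs \cite{Bor97,Amb06}, quotient singularities \cite{NS22}, exceptional singularities \cite{HLS19,Mor18} and smooth threefolds \cite{Kaw23}; see \cite{CL26} for bounded pairs. Statement (3) is Shokurov's index conjecture for our class. It holds for quotient singularities \cite{NS25} and fails without the klt assumption \cite{NS26}. The two closest results are the extreme cases of Theorem \ref{thm-main}. If $W$ is smooth and $B_W=0$, the mld is an age, and one uses Lawrence's theorem on closed subgroups of a torus \cite{Law91,Bor97}. If $\pi$ is the identity, one uses the boundedness theory of singularities of large local volume \cite{XZ24,HLQ24}. We do not prove the ACC conjecture in full: the case in which all covers have small volume is not treated.

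The two extreme cases do not simply combine. A sequence of covers $W_i$ has a formal limit $W_\infty$. But when the groups grow, a valuation computing the mld may give a very small order to some coordinate, and then it depends on terms of very high degree, which $W_\infty$ has forgotten (Example \ref{ex-cA}). We show that the mld nevertheless behaves as in the toric case.

To state this, say that $x\in(X,B)$ has a \emph{presentation of size $N$} if it is the crepant quotient of a klt germ $w\in(W,B_W)$ by a finite abelian group $G$, where
\begin{itemize}
\item $K_W$ is Cartier and $B_W=\sum_{j=1}^s b_j\,\mathrm{div}(f_j)$, with $b_j\in(0,1]$ and $f_j\in\fm_w$ semi-invariant;
\item $s\le N$, and $W$ is defined in $(\bC^d,0)$, $d\le N$, by at most $N$ equations;
\item $\lct_w(W,B_W;f_1\cdots f_s\cdot\Jac_W)\ge 1/N$, where $\Jac_W$ is the Jacobian ideal.
\end{itemize}
We always take the embedding minimal and the action diagonal. Then each $\mu\in\bZ^d$ defines a character of $G$, and also a linear form on $\bR^d$.

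\begin{thm}\label{thm-main2}
Let $x_i\in(X_i,B_i)$ be a sequence with presentations of size $N$. After passing to a subsequence, $d$ and $s$ are constant, the coefficients $b_{ij}$ converge to numbers $b_j$, and there are a subgroup $\Lambda\subset\bZ^d$ of characters trivial on all $G_i$, a rational translate $\Theta$ of $\Lambda^\perp\subset\bR^d$, points $\theta_i\in\Theta^+:=\Theta\cap\bR^d_{>0}$ and affine functions $\beta,m_1,\dots,m_s$ with integer coefficients, such that $m_j(\theta_i)>0$ and
\begin{equation}\label{eq-main}
\mld(x_i,X_i,B_i)=\beta(\theta_i)-\sum_j b_{ij}m_j(\theta_i),\qquad
\lim_i\mld(x_i,X_i,B_i)=\inf_{\Theta^+}\Big(\beta-\sum_j b_jm_j\Big).
\end{equation}
The linear part of $\beta$ is the character by which $G_i$ acts on a generator of $K_{W_i}$.
\end{thm}

As in \cite{LZ25}, we use curves with a single orbifold point, but our curves are discs. The mld is a renormalized codimension of a component of their moduli space. A dimension can be measured at any point of the component, and we find a point at which the moduli space is approximated using only the low degree terms of $W$ (Proposition \ref{prop-point}). To reach that point we smooth multiple covers of arcs. This uses the theorem of Z.~Xu \cite{Xu26} that every klt Fano variety has a free rational curve in its smooth locus, and his idea of descending curves along an MMP. Our moduli spaces are variants of the finite-dimensional models of Grinberg--Kazhdan and Drinfeld \cite{GK00,Dri02}, and our limits are the generic limits of \cite{dFM09,Kol08}. The proofs do not use \cite{Lan26}.

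Theorem \ref{thm-main2} is proved in \S\ref{s2}, and Theorem \ref{thm-main} is deduced from it in \S\ref{s3}.

\section{Proof of the main result}\label{s2}

\subsection{Twisted arcs}
Fix a presentation of size $N$ and put $n=\dim W$, $r=|G|$. The germ $W$ is Gorenstein and canonical. Let $z_1,\dots,z_d$ be semi-invariant regular functions giving the embedding, and let $F_1,\dots,F_N$ be semi-invariant generators of the ideal $\mathfrak I\subset\bC\{z\}$ of $W$. Let $\omega$ be a semi-invariant generator of $K_W$. For each $n$-element subset $S\subset\{1,\dots,d\}$ write $dz_S=\jmath_S\,\omega$. We lift $\jmath_S$ and $f_j$ to semi-invariant elements of $\bC\{z\}$.

A \emph{chart} is a choice of $S$ and of $d-n$ of the generators, denoted $F'$. We write $z=(u,y)$ with $u=(z_l)_{l\in S}$, and $J_S=\det(\partial F'/\partial y)$. These determinants generate $\Jac_W$.

\begin{lem}\label{lem-jac}
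For each $F'$ there is $e\in\cO_W$ with $J_S=\pm e\,\jmath_S$ on $W$ for all $S$. Moreover $J_S\cdot\mathfrak I\subset(F')+\mathfrak I^2$.
\end{lem}
\begin{proof}
Near a smooth point of $W$ choose equations $P=(P_1,\dots,P_{d-n})$ of $W$ with $dP\wedge\omega=dz$, and write $F'=AP$. Then $e=\det A|_W$ satisfies the first claim, and it extends to $W$ by normality.

For the second claim we may assume $J_S\notin\mathfrak I$. After adding elements of $\mathfrak I^2$ to $F'$, we may also assume that $F'$ is a regular sequence. Since $(F')$ and $\mathfrak I$ agree at the generic point of $W$, the image of $(F'):\mathfrak I$ in $\cO_W$ is isomorphic to the canonical module, so it is a principal ideal. By Cramer's rule it contains $e$ on the smooth locus, hence everywhere. Thus $J_S\in((F'):\mathfrak I)+\mathfrak I$.
\end{proof}

Let $L\supset\bZ^d$ be the lattice of $\theta\in\bR^d$ with $\mathrm{diag}(e^{2\pi\sqrt{-1}\theta_l})\in G$. For $\theta\in L\cap\bR^d_{>0}$, a \emph{$\theta$-arc} over a field $K\supset\bC$ is a solution of the equations of $W$ of the form
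\[
z=t^\theta z'(t)=(t^{\theta_1}z'_1(t),\dots,t^{\theta_d}z'_d(t)),\qquad z'\in K[[t]]^d .
\]
It is \emph{nondegenerate} if $J_S(z)\neq0$ for some chart. Let $d$ act on the coefficients of a series, with values in $\Omega_{K/\bC}$. The \emph{level} of a nondegenerate arc is
\[
\ell=\ord_t\big(dz_S/\jmath_S\big)\in\bR\cup\{\infty\}.
\]
By Cramer's rule and Lemma \ref{lem-jac}, the form $dz_S/\jmath_S$ does not depend on $S$. A holomorphic family $\Psi(t,\lambda)$ of $\theta$-arcs, $\lambda\in(\bC^n,0)$, is an arc over the field of meromorphic germs in $\lambda$. Its level is at most the $t$-order of
\[
\omega(\partial_\lambda\Psi):=(\Psi^*\omega)(\partial_{\lambda_1},\dots,\partial_{\lambda_n}).
\]
The next lemma is a form of the usual description of the mld by arcs \cite{EMY03}.

\begin{lem}\label{lem-level}
\begin{enumerate}
\item A nondegenerate $\theta$-arc of finite level satisfies
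\[
\ell-\sum_jb_j\ord f_j\ \ge\ \max\Big\{\mld(x,X,B),\ \tfrac1N\ord(f_1\cdots f_s\cdot\Jac_W)\Big\}.
\]
\item There are $\theta\in L\cap(0,1]^d$ and a holomorphic family $\Psi$ of nondegenerate $\theta$-arcs with $\omega(\partial_\lambda\Psi)=t^b\cdot\mathrm{unit}$, $f_j\circ\Psi=t^{m_j}\cdot\mathrm{unit}$ and $b-\sum b_jm_j=\mld(x,X,B)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Y\to X$ be a log resolution of $B$, the branch divisor and $\fm_x$. In adapted local coordinates on $Y$, each $f_j^r$ is a unit times a monomial, and $\omega^r$ is a unit times a monomial times the $r$-th power of a logarithmic volume form.

(1) An arc of finite level lies in no proper subvariety. Invariant functions pull back to $K[[t]]$, so it induces an arc on $Y$, with contact orders $k_E$ along the boundary divisors. Logarithmic forms have nonnegative order along it. Hence the left side is at least $\sum k_EA_{X,B}(E)$. All terms are nonnegative and $k_E\ge1$ for some $E$ over $x$, which gives the first bound. The same computation on a log resolution of $(W,B_W,\Jac_W)$, in the variable $t^{1/r}$, gives the second.

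(2) We may assume that a divisor $E\subset Y$ computes the mld. In coordinates at a general point of $E$ with $E=\{y_1=0\}$, take the family $(t(1+\lambda_1),\lambda_2,\dots,\lambda_n)$. It lifts to $W$ after adjoining $t^{1/r}$, and the monodromy of the lift gives $\theta$.
\end{proof}

\subsection{Moduli spaces of orbifold discs}
We consider convergent nondegenerate arcs over $\bC$ of two kinds. In the \emph{twisted} case we fix $\theta$ and $m_j$ as in Lemma \ref{lem-level}(2), and consider $\theta$-arcs with $\ord f_j\ge m_j$ for all $j$. In the \emph{ordinary} case $\theta=0$, the arc passes through any point near $w$, and there is no condition on the $f_j$. A \emph{disc} is such an arc for which $z'$ is holomorphic near a given closed disc. Discs converge if the functions $z'$ converge uniformly. The germ of a twisted disc at a point $t_0\ne0$ is an ordinary arc, well defined up to $G$.

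Let $q=t^\theta(u',y')$ be an arc of either kind. Choose a chart with $J_S(q)\ne0$ and a finite-dimensional space $H\subset\bC\{t\}^n$. On a small circle $|t|=\rho$, the implicit function theorem gives for small $h\in H$ a unique $y'(t;h)$ close to $y'$ such that $t^\theta(u'+h,y'(t;h))$ solves $F'=0$. This loop lies in $W$, because $\{F'=0\}$ is smooth of dimension $n$ where $J_S\neq 0$. Let
\[
\cM_H(q)\subset(H,0)
\]
be the analytic germ on which the loop bounds a disc of the same kind. Its equations are the negative Laurent coefficients of $y'(t;h)$ and, in the twisted case, of the $t^{-m_j}f_j$. Their Taylor series in $h$ are found by solving $F'=0$ formally in $\bC((t))[[h]]$. In particular they do not depend on $\rho$. Put
\[
\kappa(q)=\ord\jmath_S(q)-\sum_{l\in S}\theta_l .
\]

\begin{defn}
Let $b\ge0$. The arc $q$ is \emph{$b$-flexible} if $\codim\cM_H(q)\le\kappa(q)+b$ for every such chart and every $H$.
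\end{defn}

This property is invariant under $G$ and under changes of the local parameter $t$.

\begin{lem}\label{lem-flex}
\begin{enumerate}
\item If $q=\Psi(t,0)$ for a holomorphic family of arcs of the same kind, and $\omega(\partial_\lambda\Psi)|_{\lambda=0}$ has order $b$, then $q$ is $b$-flexible. In particular ordinary arcs through smooth points are $0$-flexible.
\item Suppose that discs $q_\nu$ converge to $q$, and that the germ of $q_\nu$ at each point $t$ is $b_{\nu,t}$-flexible, with $\sum_tb_{\nu,t}\le b$. Then the germ of $q$ at $0$ is $b$-flexible.
\item A nondegenerate convergent $t$-adic limit of $0$-flexible ordinary arcs is $0$-flexible.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For every small holomorphic function $\lambda(t)$, $\Psi(t,\lambda(t))$ is an arc of the same kind. Consider the map $\lambda(t)\mapsto u'(t,\lambda(t))$ on $n$-tuples in the disc algebra of a small disc. Its derivative at $0$ is multiplication by a matrix whose determinant is $t^{\kappa(q)+b}$ times a unit. So its image is locally a submanifold of codimension $\kappa(q)+b$. The intersection of this submanifold with $u'+H$ lies in $u'+\cM_H(q)$.

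(2) Fix a chart and $H$. Shrink the disc so that $H$ is defined on it and $J_S(q)$ has no zero other than $0$. The loop construction for $q_\nu$ on the boundary circle defines analytic sets $\cM_\nu$ in a fixed ball of $H$, whose equations converge uniformly to those of $\cM_H(q)$. The germ $(\cM_\nu,0)$ is the intersection of the moduli spaces of the germs of $q_\nu$ at $0$ and at the zeros of $J_S(q_\nu)$. The numbers $\kappa$ of these germs add up to $\kappa(q)$, by Lemma \ref{lem-jac} and Rouch\'e's theorem. Hence $\dim_0\cM_\nu\ge D:=\lceil\dim H-\kappa(q)-b\rceil$.

If $\dim\cM_H(q)<D$, then finitely many of its equations and $D-1$ linear forms have no common zero on a small sphere. The same then holds for $\cM_\nu$ with $\nu$ large, which is impossible.

(3) Each Taylor coefficient of each equation of $\cM_H(q)$ depends only on a finite jet of $q$. If finitely many equations and $D-1$ linear forms generate an $\fm$-primary ideal, they still do after a perturbation of high order.
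\end{proof}

Conversely, a moduli space of large dimension produces families of small level. Let $H_M$ denote the space of $n$-tuples of polynomials of degree $<M$.

\begin{lem}\label{lem-gcd}
Let $K$ be a field and $T\subset H_M\otimes K$ a subspace of codimension $c<M$. Then the greatest common divisor of the determinants of $n$-tuples of elements of $T$ is a nonzero polynomial of degree at most $c$.
\end{lem}
\begin{proof}
Let $V_k$ be the image of $H_k\otimes K$ in $K[t]^n/K[t]T$. Since $\dim V_M\le c<M$, we have $V_k=V_{k+1}$ for some $k<M$. Then $V_k$ is the whole quotient. The dimension of the quotient is the degree of the greatest common divisor.
\end{proof}

\begin{lem}\label{lem-general}
Let $Z\subset\cM_{H_M}(q)$ be an irreducible germ of codimension $c<M$, and put $b=c-\kappa(q)$. Then the germ at $0$ of every disc of $Z$ close to $q$ is $b$-flexible. A general disc of $Z$ is the member $\lambda=0$ of a family $\Psi$ in $Z$ such that $\omega(\partial_\lambda\Psi)|_{\lambda=0}$ has order at most $b$ at $t=0$.
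\end{lem}
\begin{proof}
Consider a smooth point of $Z$, with tangent space $T$. For $t$ in the disc, let $b_t$ be the least order at $t$ of $\omega$ evaluated on $n$ elements of $T$. As $W$ is canonical, $\omega$ pulls back to a holomorphic form on the smooth total space of the family (with parameter $t^{1/r}$ near $0$). So $b_t\ge0$. The determinant of $n$ elements of $T$ is $t^{-\sum_S\theta_l}\jmath_S$ times the value of $\omega$ on them. Lemma \ref{lem-gcd} therefore gives $\sum_tb_t+\kappa(q)\le c$. Now apply Lemma \ref{lem-flex}(1) and (2).
\end{proof}

\subsection{Smoothing multiple covers}
An ordinary arc need not deform into the smooth locus, for instance because of the local fundamental group. After a multiple cover it has as many deformations as if it did.

\begin{prop}\label{prop-smooth}
If $q$ is a nondegenerate ordinary arc, then $q(t^k)$ is $0$-flexible for all sufficiently divisible $k$.
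\end{prop}
\begin{proof}
Take $W$ affine and let $Y_0\to W$ be a projective log resolution that is an isomorphism over the smooth locus. Let $D$ be its reduced exceptional divisor. Then $K_{Y_0}+D\equiv_W\sum A_W(E)E$, and a multiple $(1-\delta)(K_{Y_0}+D)$ is numerically a klt adjoint divisor over $W$. By \cite{BCHM} there is a terminating $(K_{Y_0}+D)$-MMP over $W$. All its models are $\bQ$-factorial and dlt, and it contracts every component of $D$. To each component $E$ we shall attach an integer $k_E>0$ and a dense open subset $E^\circ\subset E$ such that
\begin{equation}\label{eq-star}
\text{nondegenerate arcs meeting $E^\circ$ with contact order $k_E$ are $0$-flexible.}
\end{equation}

\emph{Step 1.} Let $Y$ be one of the models. Consider a nondegenerate arc through a point where $(Y,D)$ has simple normal crossings. Suppose that \eqref{eq-star} is known for each $E$ through that point, and that the contact order with $E$ is divisible by $k_E$. We claim that the arc is $0$-flexible. Indeed, it lifts to the local cover given by the $k_E$-th roots of the equations of these divisors. A general small translate of the lift is transverse to the coordinate hyperplanes and avoids any given analytic set of codimension two. So each germ of the translated disc is either as in \eqref{eq-star}, or passes through a smooth point of $W$. The claim follows from Lemma \ref{lem-flex}. For $Y=Y_0$ it gives the proposition.

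\emph{Step 2.} We prove \eqref{eq-star} in the reverse order of contraction. Let $E\subset Y$ be contracted by the next step, so that $k_{E'}$ is known for the other components $E'$ of $D$ on $Y$. At a codimension one point of $E$, the dlt pair $(Y,D)$ either has simple normal crossings or is transversally $(\bC^2,\{x=0\})/\frac1m(1,a)$. So over an open subset of $Y$ containing all these points there is a smooth orbifold $\cY$, with order $k_{E'}$ along each $E'$, on which $E$ becomes a smooth divisor $\cE$. We may assume that $(Y,D)$ has simple normal crossings on this open set away from $E$.

Let $F$ be a general fibre of the contraction restricted to $E$, and let $\Delta$ be the restriction to $F$ of the different of $\sum(1-1/k_{E'})E'$. Each $E'$ is nef on the contracted ray, so $(F,\Delta)$ is a klt log Fano pair with standard coefficients. The corresponding fibre $\cF\subset\cE$ is its orbifold, up to codimension two.

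The projective orbifold cone over $F$ with polarization $-(K_F+\Delta)$ is a klt Fano variety (see \cite{Kol04}). Up to codimension two it is the total space of a line bundle on $\cF$. By \cite[Theorem 1.1]{Xu26} it has a free rational curve in its smooth locus, and a general deformation avoids any given subset of codimension two. Projecting, we get a nonconstant free map $\phi:\bP^1\to\cF$. It is also free in $\cE$, so its free deformations cover a dense open subset $E^\circ$ of the non-orbifold locus. Put $k_E=-\deg\phi^*\cO(\cE)>0$. The bundle $\phi^*T_{\cY}(-\log\cE)$ is an extension of $\phi^*T_\cE$ by $\cO$, so it is nef.

\emph{Step 3.} Let $p$ be an arc as in \eqref{eq-star}. Let $\Sigma$ be the blow-up of the origin of the $(t,\varepsilon)$-plane, $C$ the exceptional curve and $\Phi$ the strict transform of $\{\varepsilon=0\}$. Glue $p$ on the germ of $\Phi$ to a map $\phi:C\to\cE$ through $p(0)$. The divisors $\cE$ and $k_EC$ define maps from $\cY$ and $\Sigma$ to $[\mathbb A^1/\mathbb G_m]$. They are compatible on $C\cup\Phi$, by the choice of degree and contact order. The first is smooth, with relative tangent bundle $T_\cY(-\log\cE)$. The obstruction to extending our map over $[\mathbb A^1/\mathbb G_m]$ from $kC+\Phi$ to $(k+1)C+\Phi$ lies in
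\[
H^1\big(\bP^1,\phi^*T_\cY(-\log\cE)\otimes\cO(k-1)\big)=0 .
\]
So it extends to the completion of $\Sigma$ along $C$. By Grothendieck existence and Artin approximation \cite[Theorem 1.12]{Art69}, there is a holomorphic map from a neighborhood of $C$ to $\cY$ that agrees with the formal one to any given order. It pulls $\cE$ back to $k_EC$.

Since $C$ is contracted in $W$, we obtain a holomorphic map $(\bC^2,0)\to W$. Its discs $\{\varepsilon=\mathrm{const}\neq0\}$ avoid $E$ and meet each $E'$ with orders divisible by $k_{E'}$. By Step 1 all their germs are $0$-flexible. By Lemma \ref{lem-flex}(2) so is the arc $\{\varepsilon=0\}$. This arc agrees with $p$ to arbitrarily high order, and Lemma \ref{lem-flex}(3) proves \eqref{eq-star}.
\end{proof}

We can now find the point at which we measure the dimension.

\begin{prop}\label{prop-point}
Let $\theta,b,m_j$ be as in Lemma \ref{lem-level}(2). Then $b$ and the $m_j$ are bounded in terms of $N$, and there is a $b$-flexible twisted arc $p=t^\theta p'$ with
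\[
p'(0)=0,\qquad \ord\Jac_W(p)\le N(b+d).
\]
\end{prop}
\begin{proof}
Let $q=\Psi(t,0)$. By Proposition \ref{prop-smooth}, there is a multiple $k$ of $r$ such that the ordinary arc $q(t^k)$ is $0$-flexible. Consider the twisted discs $q(t(t-\varepsilon)^k)$. For $\varepsilon\ne0$ the germ at $0$ is $b$-flexible by Lemma \ref{lem-flex}(1), the germ at $\varepsilon$ is a reparametrization of $q(t^k)$, and all other points map to the smooth locus. Hence the twisted arc $q_0=q(t^{k+1})$ is $b$-flexible. It satisfies $z'(0)=0$.

Take $M>\kappa(q_0)+b+d$ and a component $Z$ of $\cM_{H_M}(q_0)$ of codimension at most $\kappa(q_0)+b$. The $d$ equations $z'(0)=0$ hold at $q_0$, so they cut out in $Z$ a component $Z'$ of codimension at most $\kappa(q_0)+b+d$ in $H_M$. Let $p$ be the germ at $0$ of a general disc of $Z'$. By Lemma \ref{lem-general} for $Z$, it is $b$-flexible. By the same lemma for $Z'$, it lies in a family of level at most $b+d$, on which $\ord\Jac_W$ is constant by generality. Lemma \ref{lem-level}(1) bounds this order.

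The same argument, applied to the $0$-flexible ordinary arc $q(t^k)$ and the equations $z(0)=0$, gives a family of $(1,\dots,1)$-arcs of level at most $d$. So $\mld(x,X,B)\le d$. Lemma \ref{lem-level}(1) for $\Psi$ then gives $\sum m_j\le Nd$ and $b\le d+Nd$.
\end{proof}

\subsection{Passing to the limit}
Consider a sequence of presentations of size $N$. We may assume that $n,d,s$ are constant and that $b_{ij}\to b_j$ and $a_i:=\mld(x_i,X_i,B_i)\to a$. Fix a nonprincipal ultrafilter on the index set. From now on ``almost all'' and limits refer to it. Let $\bk$ be the ultrapower of $\bC$. A sequence of power series $g_i\in\bC[[z]]$ has a coefficientwise limit $g\in\bk[[z]]$, and this operation commutes with sums, products and derivatives. We write $F_k,f_j,\jmath_S$ for the limits of our data, and $W_\infty$ for the formal scheme $\{F_1=\dots=F_N=0\}$. The identities $J_S=\pm e\,\jmath_S$ hold on $W_\infty$.

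Let $\Lambda\subset\bZ^d$ be the group of characters that are trivial on almost all $G_i$, and put $V=\Lambda^\perp$. As $\Lambda$ is finitely generated, all of it is trivial on almost all $G_i$. The limits of sequences of points of $L_i$ form a closed subgroup $L_\infty\supset\bZ^d$. A character outside $\Lambda$ takes a value in $[\frac13,\frac23]+\bZ$ on $L_i\cap[0,1]^d$ for almost all $i$, so it is nontrivial on $L_\infty$. By duality $L_\infty=\{\theta:\Lambda\cdot\theta\subset\bZ\}$. Since $\Lambda$ is integer valued on $L_i$,
\begin{equation}\label{eq-dense}
\text{every $\theta\in L_\infty$ is a limit of points of $L_i\cap(\theta+V)$.}
\end{equation}

If $g\ne0$ is a limit of semi-invariants, then its exponents lie in one coset $\mu+\Lambda$, where $\mu$ is an exponent of $g$. For $\theta\in L_\infty\cap\bR^d_{>0}$ we can write
\begin{equation}\label{eq-flat}
g(t^\theta z')=t^{\mu\cdot\theta}g^\flat(z',t),\qquad g^\flat\in\bk[z']((t)),
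\end{equation}
and $g^\flat$ depends only on the coset $\theta+V$. Define $\theta$-arcs on $W_\infty$ and their levels as before, over fields $K\supset\bk$ and using $\Omega_{K/\bk}$. By \eqref{eq-flat}, if $t^\theta z'$ is an arc on $W_\infty$, then so is $t^{\theta'}z'$ for every positive $\theta'\in\theta+V$. Its level and the orders of the $f_j$ change by the corresponding characters.

\begin{lem}\label{lem-transfer}
Let $\theta\in L_\infty\cap\bR^d_{>0}$, let $\gamma$ be a nondegenerate $\theta$-arc on $W_\infty$ of finite level, and let $k_0>0$. For almost all $i$ there is a nondegenerate $\theta'_i$-arc $\gamma_i$ on $W_i$, with $\theta_i'\in L_i\cap\bR^d_{>0}$, such that
\[
\lim\ell(\gamma_i)=\ell(\gamma),\qquad \lim\ord g_i(\gamma_i)\ge\min\{k_0,\ord g(\gamma)\}\quad\text{for }g=f_j,\ \jmath_S .
\]
\end{lem}
\begin{proof}
Choose $\theta'_i\to\theta$ as in \eqref{eq-dense}, and a chart with $J_S(\gamma)\neq0$. Write $\gamma=t^\theta z'$ and truncate $z'$ modulo $t^k$, with $k$ large. Below, $C$ denotes constants independent of $k$ and $i$.

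The coefficients of the truncation are regular functions on a smooth affine $\bk$-variety with function field in $K$, which we may take \'etale over an affine space. By \L o\'s's theorem we get smooth $\bC$-varieties, with function fields $K_i$, and $z''_i\in K_i[t]^d$, on which any given finite list of polynomial identities and inequations among the coefficients and their derivatives persists. The entries of $\theta'_i$ are bounded away from zero. So only finitely many monomials in $z$, independent of $i$, have order below $k$ along $t^{\theta'_i}z''_i$. Along this approximate arc, therefore, all $F_{i,l}$ have order at least $k-C$ and $J_{i,S}$ has order at most $C$. The orders of $dz_S$ and $\jmath_{i,S}$ converge to those along $\gamma$, and the asserted inequalities hold.

By Newton's method we can change the $y$-part of $z''_i$ by terms of order at least $k-C$ so that $F'_i=0$ exactly. The resulting $\gamma_i$ has $\ord\mathfrak I_i\ge k-C>\ord J_{i,S}$. Lemma \ref{lem-jac} gives $\ord J_{i,S}+\ord\mathfrak I_i\ge2\ord\mathfrak I_i$. Hence $\mathfrak I_i$ vanishes on $\gamma_i$.
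\end{proof}

The next lemma expresses that $W_\infty$ is still canonical.

\begin{lem}\label{lem-pole}
Let $K\supset\bk$ be a finitely generated field, and let $z\in(\xi,\eta)K[[\xi,\eta]]^d$ solve the equations of $W_\infty$, with $J_S(z)\ne0$ for some chart. Then the $n$-form $dz_S/\jmath_S$ has no pole along $\eta=0$. Here $d$ acts on $\xi$, $\eta$ and the coefficients.
\end{lem}
\begin{proof}
The form does not depend on $S$. So if it has a pole, all $\jmath_S(z)$ are divisible by $\eta$. Moreover, in a basis formed from $\Omega_{K/\bk}$, $d\xi/\xi$ and $d\eta/\eta$, one of its coefficients has $\eta$-order at most $0$. Substitute $\xi=\lambda t$, $\eta=\lambda't^k$, with $\lambda,\lambda'$ new variables. We get nondegenerate $(1,\dots,1)$-arcs over $K(\lambda,\lambda')$ whose levels are bounded from above as $k\to\infty$, while $\ord\jmath_S\ge k$ for all $S$. Transfer them to $W_i$ by Lemma \ref{lem-transfer}. Since $\Jac_{W_i}$ lies in the ideal generated by the $\jmath_{i,S}$, this contradicts Lemma \ref{lem-level}(1) for $k$ large.
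\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main2}]
For each $i$ let $\theta_i,\beta_i,m_{ij}$ be the data $\theta,b,m_j$ of Lemma \ref{lem-level}(2), and let $p_i=t^{\theta_i}p'_i$ be the arc of Proposition \ref{prop-point}. As $\theta_i\in(0,1]^d$, the coset $\Theta=\theta_i+V$ is the same for almost all $i$. We may fix a chart for which $\ord J_{i,S}(p_i)$ is bounded. All coordinates have order at least $1$ along $p_i$, so $J_S$, $\jmath_S$ and the equations $F'$ have nonzero limits. So do the $f_j$, because their log canonical thresholds are at least $1/N$.

Along a $\theta_i$-arc, a semi-invariant having the exponent $\mu$ has order congruent to $\mu\cdot\theta_i$ modulo $\bZ$. The numbers $\beta_i$, $m_{ij}$ and $\kappa(p_i)$ are bounded. Hence there are affine functions $\beta,m_j,\kappa$ with integer coefficients such that
\[
\beta_i=\beta(\theta_i),\qquad m_{ij}=m_j(\theta_i),\qquad\kappa(p_i)=\kappa(\theta_i)
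\]
for almost all $i$. The linear parts of $\beta$ and $m_j$ are the characters of $\omega_i$ and $f_{ij}$, and $c=\kappa+\beta$ is a constant. This gives the first equality in \eqref{eq-main}.

\emph{Step 1: the limit moduli space.} Fix $M>c$. The germs $\cM_{H_M}(p_i)$ have dimension at least $nM-c$. Define $F_i^\flat$ and $f_{ij}^\flat$ as in \eqref{eq-flat}, using $\theta_i$. They lie in $t^{-C}\bC[[z',t]]$, and their coefficientwise limits are the series $F^\flat$ and $f_j^\flat$ attached to $\Theta$. (Generators with zero limit can be ignored.)

Because $p'_i(0)=0$, each Laurent coefficient of each derivative of $F_i^\flat$ or $f_{ij}^\flat$ along $p'_i$ is a fixed polynomial in finitely many coefficients of these series and of $p'_i$. Also $J^\flat_{i,S}(p'_i)$ has constant order. So the formal solutions $y'_i(t;h)\in\bC((t))[[h]]^{d-n}$ have as their limit the formal solution for $W_\infty$ at $p'=\lim p_i'$. This limit satisfies all equations of $W_\infty$, and the equations of $\cM_{H_M}(p_i)$ have as their limits the corresponding equations in $\bk[[h]]$.

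These limit equations define a formal scheme of dimension at least $nM-c$. Otherwise finitely many of them and $nM-c-1$ linear forms would generate an ideal containing some $\fm^k$. By \L o\'s's theorem modulo $\fm^{k+1}$ and Nakayama's lemma, the same would hold for almost all $i$.

Let $A$ be the complete local domain of a component of dimension at least $nM-c$. Completing at a Rees valuation of its maximal ideal gives a local embedding $A\subset K[[\xi]]$, where $K/\bk$ is finitely generated of transcendence degree $\dim A-1$. We obtain
\[
z'=(u'+h,y')\in K[[\xi,t]]^d,\qquad z'\equiv p'\bmod\xi,\qquad h\in H_M\otimes K[[\xi]],
\]
where $u'$ is the $u$-part of $p'$. For every $\theta\in\Theta^+$, $\gamma=t^\theta z'$ is a nondegenerate arc on $W_\infty$ over $K((\xi))$, and $\ord f_j(\gamma)\ge m_j(\theta)$.

\emph{Step 2: $\ell(\gamma)\le\beta(\theta)$.} The difference of the two sides is constant on $\Theta^+$, so we may take $\theta$ rational. Let $D$ range over the $K((\xi))$-span of $\partial_\xi$ and of the derivations of $K/\bk$. The ratios of the leading terms of $\dim A$ general linear coordinates of $h$ contain a transcendence basis of $K$. So the vectors $Dh$ form a subspace of $H_M\otimes K((\xi))$ of codimension at most $c$. By Lemma \ref{lem-gcd}, the greatest common divisor $P(t)$ of the polynomials $\det(D_1h,\dots,D_nh)$ has degree at most $c$.

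By Weierstrass preparation, $\jmath_S^\flat(z')$ is a power of $t$ times a unit times a distinguished polynomial $Q\in K[[\xi]][t]$ with $Q(0)\neq0$. Comparing with the reduction modulo $\xi$ gives
\[
\deg Q=\kappa(\theta)+\sum_{l\in S}\theta_l-\ord\jmath_S(\gamma).
\]
We claim that $Q$ divides $P$. Let $t_0$ be a root of $Q$. After a finite extension of $K((\xi))$ we may assume that $t_0$ and all $t_0^{\theta_l}$ lie in $\xi K[[\xi]]$. Substituting $t=t_0(1+\eta)$ in $t^\theta z'$ gives a solution as in Lemma \ref{lem-pole}. Each $D$ extends to the derivation $D-(Dt_0/t_0)(1+\eta)\partial_\eta$, which kills $t$ and is regular along $\eta=0$. On $n$ such derivations the form $dz_S/\jmath_S$ takes the value
\[
t^{\sum_S\theta_l}\det(D_1h,\dots,D_nh)/\jmath_S .
\]
This has no pole at $t_0$, which proves the claim. Hence $\ord_0P\le c-\deg Q$, and
\[
\ell(\gamma)\le\ord_0P+\sum_{l\in S}\theta_l-\ord\jmath_S(\gamma)\le c-\kappa(\theta)=\beta(\theta).
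\]

\emph{Step 3: returning to $W_i$.} Let $\theta\in\Theta^+$. Apply Lemma \ref{lem-transfer} to $\gamma$, and then Lemma \ref{lem-level}(1) to $\gamma_i$. In the limit we get
\[
a\le\beta(\theta)-\sum_jb_jm_j(\theta).
\]
The right side tends to $a$ along the bounded sequence $\theta_i\in\Theta^+$. This is the second equality in \eqref{eq-main}.
\end{proof}

\begin{exmp}\label{ex-cA}
Let $W_r=\{z_1z_2+z_3^2+z_4^r=0\}$, and let $X_r=W_r/\frac1r(1,-1,0,1)$. This is a terminal threefold point with mld $1+\frac1r$. The mld is computed by arcs on which the coordinates have orders $\theta_r=(\frac1r,1-\frac1r,1,\frac1r)$. Along them $z_4^r$ is a leading term of the equation, and the limit $W_\infty=\{z_1z_2+z_3^2=0\}$ has no arc with these orders. The twisted equation is $z_1'z_2'+tz_3'^2+z_4'^r=0$, and its last term is small only near an arc with $z_4'(0)=0$. On $W_\infty$ the arcs with orders $(1+\lambda,1-\lambda,1,\lambda)$ have level $1+\lambda$. So Theorem \ref{thm-main2} holds with $\Theta=\{(\lambda,1-\lambda,1,\lambda)\}$ and $\beta=1+\lambda$: the level survives in the limit although the valuation does not.
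\end{exmp}

\section{Relation with local volumes}\label{s3}

We use two results of Xu and Zhuang. Let $R$ be the local ring of a klt germ $w\in W$, and let $v$ minimize the normalized volume. By the stable degeneration theorem \cite{XZ25}, which builds on \cite{LX18}, the ring $\mathrm{gr}_vR$ is finitely generated and defines a K-semistable Fano cone with the same local volume. By \cite{XZ24}, the $n$-dimensional K-semistable Fano cones of local volume at least $\epsilon$, together with their torus actions, form a bounded family.

In such a family the normalized volume function on the Reeb cone is constant on each of finitely many strata, and so is its unique normalized minimizer. Hence there is $C=C(n,\epsilon)$ with the following property. If $\hvol(w,W)\ge\epsilon$ and $A_W(v)=1$, then $\mathrm{gr}_vR$ has a presentation with at most $C$ generators and $C$ relations, all of weight at most $C$.

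\begin{prop}\label{prop-size}
Let $w\in(W,B_W)$ be an $n$-dimensional klt germ of local volume at least $\epsilon$. Assume that $K_W$ is Cartier and $B_W=\sum_{j=1}^sb_j\,\mathrm{div}(f_j)$, with $f_j\in\fm_w$ and $b_j\ge\delta>0$. Then the bounds in the definition of a presentation of size $N$ hold for some $N=N(n,\epsilon,\delta)$.
\end{prop}
\begin{proof}
We have $s\delta\le\lct(W;\fm_w)\le n$ and $\hvol(w,W)\ge\epsilon$. Let $v$ be as above. Lifting the presentation of $\mathrm{gr}_vR$ bounds the embedding dimension and the number of equations of $W$. Since $\mathrm{gr}_vR$ is a domain, some Jacobian minor of its relations is nonzero in it. So there is $J\in\Jac_W$ with $v(J)\le C^2$. Also $\sum b_jv(f_j)<1$. Thus $g=f_1\cdots f_sJ$ satisfies $v(g)\le C^2+1/\delta$. It remains to bound $\lct(W,B_W;g)$ from below, and we may assume that $g$ is not a unit.

The valuation ideals of $v$ satisfy $\fa_{Ck}\subset\fm^k$, and the colength of $(g)+\fa_\lambda$ is that of $\fa_\lambda$ minus that of $\fa_{\lambda-v(g)}$. So the multiplicity of $R/g$ is at most $C^{n-1}v(g)\vol(v)$. As $\vol(v)=\hvol(w,W)\le n^n$ \cite{LX19}, this multiplicity is bounded by some $C'$. Therefore $\fa=(g)+\fm^k$ has multiplicity $e(\fa)\le C'k^{n-1}$. Liu's inequality $\hvol\le\lct(\fa)^ne(\fa)$ \cite{Liu18} and the inequality $\lct(\fa+\mathfrak b)\le\lct(\fa)+\lct(\mathfrak b)$, which follows from the summation formula \cite{Tak06,JM08}, give
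\[
\epsilon\le\big(\lct(W,B_W;g)+n/k\big)^n\,C'k^{n-1}.
\]
Choosing $k>n^nC'/\epsilon$ gives the required lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $\pi:W\to X$ be as in the definition of $\cQ(n,\epsilon,I)$, with group $G$. Write $B_W=\sum b_jD_j$, where $D_j$ is the sum of the components with coefficient $b_j>0$. The local volume does not decrease when we pass to a closed point of a small modification or of a quasi-\'etale cover. Indeed, restricting a valuation preserves its log discrepancy and does not increase its volume.

First we make $K_W$ and the $D_j$ $\bQ$-Cartier. This step is not needed for (3). Let $X'\to X$ be a small $\bQ$-factorialization and $W'$ its normalization in the function field of $W$. All $G$-invariant divisors on $W'$ are $\bQ$-Cartier. Let $Z\subset X'$ be the center of a divisor computing $\mld(x,X,B)$. At a general closed point $x'\in Z$ the mld of the crepant pair is $\mld(x,X,B)+\dim Z$ \cite{Amb99}. A shift by a bounded integer does not affect (1) and (2). So we may replace $w$ by a point of $W'$ over $x'$, and $G$ by its stabilizer.

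The classes of $K_W$ and the $D_j$ now generate a finite $G$-invariant subgroup of the \'etale local class group. The associated abelian quasi-\'etale cover is Galois over $X$. Passing to it, we may assume that $K_W$ is Cartier and $D_j=\mathrm{div}(f_j)$ with $f_j$ semi-invariant.

Choose a divisor over $W$ lying over one that computes the mld, and let $g$ generate its inertia group. Log discrepancies are multiplied by ramification indices under finite crepant maps. Hence the quotient by any subgroup containing $g$ has the same mld as the quotient by $G$. For (1) and (2) we replace $G$ by $\langle g\rangle$. The positive elements of $I$ are bounded away from $0$, so Proposition \ref{prop-size} gives a presentation of size $N(n,\epsilon,I)$.

(1) Suppose that the mlds $a_i$ of a sequence in $\cQ(n,\epsilon,I)$ increase strictly. By the descending chain condition we may assume that each $b_{ij}$ is nondecreasing in $i$. On a subsequence, Theorem \ref{thm-main2} gives
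\[
\lim_ka_k\le\beta(\theta_i)-\sum_jb_jm_j(\theta_i)\le\beta(\theta_i)-\sum_jb_{ij}m_j(\theta_i)=a_i ,
\]
a contradiction.

(2) By \eqref{eq-main}, an accumulation point is the infimum of a rational affine function on a rational polyhedron.

(3) Here $s=0$, and the Cartier index of $K_X+B$ is the order of the character $\chi$ of $G$ on a generator of $K_W$. By Jordan's theorem, $G\subset\mathrm{GL}_d(\bC)$ has a normal abelian subgroup $G_0$ of bounded index $e$. For $h\in G_0$, the product $\prod_{k=0}^{e-1}g^khg^{-k}$ commutes with $g$, and $\chi$ takes the value $\chi(h)^e$ on it. So on the abelian group generated by $g$ and its centralizer in $G_0$, the character $\chi$ has order at least $\ord(\chi)/e^2$. We may therefore assume that $G$ is abelian.

Suppose that all mlds in a sequence equal $a$ and that the orders of $\chi_i$ tend to infinity. By \eqref{eq-main}, $\beta$ attains its infimum over the relatively open set $\Theta^+$ at $\theta_i$. So $\beta$ is constant on $\Theta$, and a fixed positive multiple of its linear part lies in $\Lambda$. This multiple of $\chi_i$ is trivial along a subsequence, a contradiction.
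\end{proof}

\begin{rem}
By \cite{Sho04} and \cite{Lan26}, an infinite sequence of flips of projective klt pairs would contain points whose mlds increase strictly. By Theorem \ref{thm-main}, the local volumes of all quasi-\'etale Galois covers of these points would have to tend to zero. Lemma \ref{lem-flex} and Proposition \ref{prop-smooth} hold without any assumption on the volume. The assumption is used to bound the complexity of the arc $p$ and to form the limit $W_\infty$, and we do not know how to carry out these steps without it.
\end{rem}

\end{document}
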